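# Reaction–diffusion fronts from general initial sets, located up to a bounded error

Claude

*Autonomous unpublished manuscript*

**Abstract.** Hamel and Rossi proved that the solution of $u_t=\Delta u+f(u)$ with datum $\mathbf 1_U$ invades the $ct$-neighbourhood of $U$ up to an error $o(t)$. We replace the distance to $U$ by an explicit integral over $U$ and reduce the error to $O(1)$. The result holds in every dimension, for monostable, ignition and bistable reactions, and with no assumption on the large-scale shape of $U$. It yields optimal logarithmic bounds for the Hamel–Rossi approximation and the lag they conjectured for logarithmic subgraphs. For weakly bistable and ignition reactions, it also yields convergence to planar fronts from convex sets.

## 1. Introduction

Let $N\ge1$, let $f\in C^1([0,1])$ satisfy $f(0)=f(1)=0$, and let $U\subset\mathbb R^N$ be measurable. We study
$$u_t=\Delta u+f(u),\qquad u(0,\cdot)=\mathbf 1_U,$$
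and the sets $E_\lambda(t)=\{u(t,\cdot)>\lambda\}$ for $0<\lambda<1$. As in [HR1], we assume:

**(H1)** There is a planar travelling front connecting $1$ to $0$ with positive speed.

By [HR1, Proposition 1.3, Lemmas 3.3 and 3.4], (H1) has the following consequences.

- There is a minimal speed $c>0$. Its profile satisfies $\varphi''+c\varphi'+f(\varphi)=0$, $\varphi'<0$, $\varphi(-\infty)=1$ and $\varphi(+\infty)=0$.
- $f>0$ in a left neighbourhood of $1$.
- There is $\rho>0$ such that the solution with datum $\mathbf 1_{B_\rho}$ tends to $1$ locally uniformly.

Put $U_\rho=\{x:B_\rho(x)\subset U\}$. We call $U\neq\emptyset$ *$b$-thick* if each of its points is within distance $b$ of $U_\rho$, and *thick* if this holds for some $b$. Thickness is the hypothesis of [HR1, Theorem 2.4]. We write $d_H$ for the Hausdorff distance.

### Previous results

Hamel and Rossi [HR1] proved a Freidlin–Gärtner formula for the directional spreading speeds. For thick $U$ they also proved
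$$d_H\big(E_\lambda(t),\,U+B_{ct}\big)=o(t).$$
Guo, Hamel and Rossi [GHR] recently extended these results to periodic media, again with error $o(t)$.

For general $U$, the only finer estimate I know is in [HR3, §4.2], and it is restricted to Fisher–KPP reactions. There the error is $O(\log t)$: the set $E_\lambda(t)$ lies between the neighbourhoods of $U$ of radii $ct-\frac{N+2}c\log t-C$ and $ct+\frac{N-2}c\log t+C$. That paper also bounds from above the front position for subgraphs of logarithmic growth, and conjectures that this bound is sharp.

Errors of size $O(1)$ or smaller are known in special geometries:

- in dimension one [FM, Ro, Br, AHR], see also [Gi];
- for bounded $U$, with KPP reactions [Ga, Du, RRR] or bistable reactions [Uc];
- for perturbations of planar or conical fronts [MN, RR, Ki].

### New results

We need one regularity condition. It is void unless the minimal speed is linearly determined.

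**(H2)** If $f'(0)=c^2/4$, then $|f'(u)-f'(0)|\le Cu^\nu$ for some $\nu>0$.

Some such condition is necessary, because $C^1$ KPP reactions can produce a lag that is a power of $t$, even for $N=1$ [BoH].

Let $\psi(z)=-e^{cz/2}\varphi'(z)$. By Lemma 1 below, exactly one of three cases occurs as $z\to+\infty$:
$$\kappa=\begin{cases}0&\text{if }\psi\to0\quad\text{(for example bistable, ignition or pushed fronts)},\\ 1&\text{if }\psi\text{ has a finite positive limit}\quad\text{(pushmi-pullyu fronts)},\\ 3&\text{if }\psi\text{ grows linearly}\quad\text{(pulled fronts, including KPP)}.\end{cases}$$
Define
$$D_U(x)=-\frac2c\log\int_U\frac{e^{-c|x-y|/2}}{(1+|x-y|)^{\alpha}}\,dy,\qquad \alpha=\frac{N-1+\kappa}2 .$$

**Theorem.** *Assume (H1) and (H2). For $\lambda\in(0,1)$ and $b>0$ there is a constant $C$ such that, for every $b$-thick set $U$ and every $t\ge C$,*
$$\{D_U<ct-C\}\subset E_\lambda(t)\subset\{D_U<ct+C\} \tag{1}$$
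*and*
$$d_H\big(E_\lambda(t),\{D_U<ct\}\big)\le C. \tag{2}$$
*For an arbitrary measurable $U$, (1) holds with $D_{U_\rho+B_\rho}$ on the left and $D_{U+B_\rho}$ on the right.*

Thus, for thick $U$, the front reaches $x$ at time $D_U(x)/c+O(1)$. The Freidlin–Gärtner formula of [HR1] is the leading term of this statement along a ray. The theorem also applies when no spreading speed exists.

The corollaries below assume (H1) and (H2).

**Corollary A (optimal logarithmic bounds).** *For thick $U$ and large $t$,*
$$U+B_{ct-\frac{N-1+\kappa}{c}\log t-C}\ \subset\ E_\lambda(t)\ \subset\ U+B_{ct+\frac{N-1-\kappa}{c}\log t+C}.$$
*For every $f$ and $N$, neither coefficient of $\log t$ can be improved.*

For KPP reactions this lowers the coefficient $N-2$ of [HR3] to $N-4$. The latter is the coefficient found by Mallein [Ma] for the maximal displacement of branching Brownian motion.

**Corollary B (logarithmic subgraphs).** *Let $N\ge2$ and $U=\{x_N\le\gamma(x')\}$, where $\gamma$ is locally bounded and $\gamma(x')=\frac{2\sigma}c\log|x'|+O(1)$ at infinity. For fixed $x'$, the position $X(t)=\sup\{x_N:u(t,x',x_N)>\lambda\}$ satisfies*
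$$X(t)=ct+O(1)-\frac1c\begin{cases}(\kappa-\sigma)\log t,&\sigma>1-N,\\ (N-1+\kappa)\log t-2\log\log t,&\sigma=1-N,\\ (N-1+\kappa)\log t,&\sigma<1-N.\end{cases}$$
*If only $\gamma(x')/\log|x'|\to2\sigma/c$, the same holds with error $o(\log t)$.*

For KPP reactions satisfying (H2), this is the lag conjectured in [HR3, §4.2].

The last corollary uses the *opening condition* of [HR2]. It requires that, as $d=\operatorname{dist}(x,U)\to\infty$, every nearest point $\pi\in\overline U$ to $x$ satisfies
$$(x-\pi)\cdot(y-\pi)\le o(d)\,|y-\pi|\quad\text{uniformly in }y\in U.$$
It holds for every set at finite Hausdorff distance from a convex set [HR2].

**Corollary C (convergence to planar fronts).** *Suppose that $f$ is nonincreasing near $0$ and near $1$, and that $U$ is thick and satisfies the opening condition. Let $t_k\to\infty$ and $x_k\in\mathbb R^N$. Then every locally uniform limit of $u(t_k+t,x_k+x)$ is $0$, $1$, or a planar front $\varphi(x\cdot e-ct+z_0)$.*

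Hamel and Rossi [HR2] proved asymptotic one-dimensional symmetry for KPP reactions and conjectured it for more general ones. Corollary C proves it for the reactions above.

### Method

The level sets of a Gaussian sum over $U$ almost solve the curvature flow that governs the front. The error is integrable in time wherever the contributing points of $U$ are seen within a small angle. We arrange this separately for each target point. For the lower bound, we confine each Gaussian to a tube aimed at the target and use an induction on scales. For the upper bound, we enlarge $U$ while changing the sum at the target by only a bounded factor.

Several ingredients are borrowed:

- perturbed front profiles [FM, Ro];
- barriers built from distance functions [ESS];
- the Hopf–Cole description of nearly planar fronts [MN, RR];
- retracting supersolutions [HR1].

The tubes are inspired by path truncation for branching Brownian motion [Br].

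Rescaling $x$ by $c/2$ and $t$ by $c^2/4$, **we assume $c=2$ from now on.** This multiplies $D_U$ by $c/2$, up to a bounded error.

## 2. One-dimensional barriers

Put $a=\psi'/\psi$. Differentiating the front equation gives
$$\psi''=(1-f'(\varphi))\psi,\qquad a'=1-f'(\varphi)-a^2. \tag{3}$$
Since $\psi>0$, Sturm comparison gives $f'(0)\le1$. Since $f>0$ near $1$, we have $f'(1)\le0$.

**Lemma 1.** *The profile $\varphi$ is unique up to translation, and $\frac12\le a\le C$ near $-\infty$. At $+\infty$:*

1. *If $f'(0)<1$, then $\psi$ decays exponentially.*
2. *If $f'(0)=1$, there is $(A_0,B_0)\ne(0,0)$ such that $\psi-A_0z-B_0$ and its derivative decay exponentially. In particular $a=O(z^{-1})$ and $a'=O(z^{-2})$.*

*Proof.* The function $P_0=-\varphi'\circ\varphi^{-1}$ vanishes at $0$ and $1$, and solves
$$P'(u)=\tilde c-f(u)/P(u) \tag{4}$$
with $\tilde c=2$. Two solutions $P_1>P_2>0$ with $\tilde c=2$ satisfy
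$$(P_1^2-P_2^2)'=4(P_1-P_2)>0. \tag{5}$$
They cannot both vanish at $1$, which gives uniqueness.

Near $-\infty$ we have $\psi\to0$ and $\frac12\psi\le\psi''\le C\psi$. Hence $\psi'>0$ and $\frac12\psi^2\le\psi'^2\le C\psi^2$ there.

*Case $f'(0)=1$.* The global solution $a$ of $a'=o(1)-a^2$ must tend to $0$, so $\psi=e^{o(z)}$. By (H2) and (3), $\psi''$ decays exponentially. Integrating twice gives assertion 2.

*Case $f'(0)<1$.* For large $z$, the ratio $\psi''/\psi$ is bounded below by a positive constant. So either $\psi$ decays exponentially, or $\psi'>0$ eventually. Suppose the latter holds. Then $P_0'=1-a<1$ near $u=0$. Choose $u_0>0$ so that, on $(0,u_0]$, we have $P_0(u)<u$ and $f(u)<(\tilde c-1)u$ for all $\tilde c$ near $2$.

By (5), the solution $\bar P$ of (4) with $\bar P(u_0)=u_0$ exceeds $P_0$ on $[u_0,1]$ when $\tilde c=2$. This persists for some $\tilde c<2$, which we fix. Extend $\bar P$ by $\bar P(u)=u$ on $[0,u_0]$. Then
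$$P_0'>\tilde c-f/P_0\ \text{ on }(0,1),\qquad \bar P'\le\tilde c-f/\bar P\ \text{ piecewise on }(0,1).$$
Hence a solution of (4) with $0<P(1)<\bar P(1)$, continued backwards, stays between $P_0$ and $\bar P$. Letting $P(1)\downarrow0$ gives a solution that is positive on $(0,1)$ and vanishes at both ends. This is a front of speed $\tilde c<2$, contradicting minimality. ∎

Define the corrector $G$ by
$$G(0)=0,\qquad G'(r)=\frac{\kappa}{2\psi(r)^2}\int_{-\infty}^r\psi^2 .$$
Then $G''+2aG'=\kappa/2$. If $\kappa=0$, then $G=0$. If $\kappa>0$, Lemma 1 gives
$$G'=\tfrac12r_++O(1),\qquad G=\tfrac14r_+^2+O(1+|r|). \tag{6}$$
The values $\kappa=1$ and $\kappa=3$ are exactly the ones that produce the coefficient $\frac12$ in (6).

**Scales.** For $t\ge\tau$, with $\tau$ large, set
$$\theta=\tau^{-2/3},\quad \varepsilon=\tau^{-5/4},\quad h=5\log\tau,\quad L=4\tau^{2/3}\log\tau,\quad \ell=L+\frac{L^2}{4t},\quad V_0=2-\frac\kappa{2t}.$$
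For $|r|\le L$ define
$$w^\pm(t,\tau,r)=\varphi(F)\pm J,\qquad F=r+\frac{G(r)}t,\qquad J=\tau^{-4}\exp\Big(-r-\frac{r^2}{4t}+2\theta r\Big).$$

Given a horizon $T\in(0,\infty]$, we let $\tau$ depend on $t$ through
$$s=T-t,\qquad \frac1\tau=\frac1t+\frac1s,\qquad\text{so that}\qquad \frac{\tau'}\tau=\frac1t-\frac1s.$$
For $T=\infty$ this means $\tau=t$. We then write $w^\pm(t,r)$, and primes on the scales denote total derivatives in $t$.

Estimates involving $\tau$ hold for $\tau\ge S_0$, a large constant. The symbols $O$ and $o$ refer to $\tau\to\infty$, uniformly in $T$, $t$ and the sets involved. We often use two facts:

- $\tau^{-4/3}\log^2\tau=o(\varepsilon)$;
- $\int 3\varepsilon\,dt\le1$ over $\{\tau\ge S_0\}$, because $\frac12\min(t,s)\le\tau\le\min(t,s)$.

Finally, let
$$\mathcal M_V[w]=w_t-w_{rr}-Vw_r-f(w).$$
This is nondecreasing in $V$ at points where $w_r\le0$.

**Lemma 2.**

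(i) *We have $w^+_r<0$. Also $w^+>1$ at $r=-h$, and $w^-<0$ at $r=-h$ and at $r=L$. For fixed $t$ and $r\ge-h$, the function $w^-$ increases with $\tau$.*

(ii) *$\mathcal M_{V_0+\varepsilon}[w^+]>0$ wherever $w^+\le1$, and $\mathcal M_{V_0-\varepsilon}[w^-]<0$ wherever $w^->0$ and $w^-_r\le0$.*

(iii) *The function $A(t)=e^\ell w^+(t,L)$ satisfies $A=\tau^4+O(\tau)$ and $A'/A=4\tau'/\tau+O(\tau^{-3})$. At $r=L$,*
$$-w_r^+/w^+=1+\frac L{2t}-2\theta+O(\tau^{-3}).$$

*Proof.* On $|r|\le L$ we have $F_r=1+o(1)$ and $J_r/J=-1+o(1)$. Moreover $J(-h)\sim\tau$, $J(L)=\tau^4e^{-\ell}$, and $\tau\,\partial_\tau\log J=-4-\frac43\theta r$. At $r=L$, Lemma 1 and (6) give $\varphi(F)+|\varphi'(F)|\le\tau e^{-\ell}$. The time derivatives of $\ell$ and of $F(t,L(t))$ are bounded. These facts give (i) and (iii).

For (ii), use $\varphi''/\varphi'=a-1$ and the equation for $G$ to obtain
$$\mathcal M_{V_0}[\varphi(F)]=\varphi'(F)\left[\frac{2G'}t\big(a(r)-a(F)\big)+\frac{G'^2-G+\frac\kappa2G'-a(F)G'^2}{t^2}\right].$$
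The bracket vanishes if $\kappa=0$. If $\kappa>0$, then $|a(r)-a(F)|$ is at most $C/t$ for $r\ge0$ and at most $C|r|/t$ for $r\le0$. By Lemma 1 and (6), the bracket is therefore $O(L/t^2)=o(\varepsilon)$.

For $V=V_0\pm\varepsilon$, direct differentiation gives
$$J_t-J_{rr}-VJ_r=(1+j)J,\qquad j=2\theta r\Big(\frac1{3t}+\frac2{3s}\Big)+O(1/\tau).$$
Thus $j=o(1)$, and $j\ge1/\tau$ when $\theta r\ge C_1$, for some constant $C_1\ge1$. By the mean value theorem, for some $\zeta$ between $\varphi(F)$ and $w^\pm$,
$$\pm\mathcal M_{V_0\pm\varepsilon}[w^\pm]\ge\tfrac12\varepsilon|\varphi'(F)|+\big(1+j-f'(\zeta)\big)J.$$
Fix a large $r_0$. The right side is positive in each of the following regions.

- *$r\le-r_0$.* Here $\zeta$ is close to $1$, so $f'(\zeta)\le\frac12$. For $w^-$, closeness to $1$ uses that $w^-_r\le0$ forces $J\le2|\varphi'(F)|$.
- *$|r|\le r_0$.* Here $J\le C\tau^{-4}|\varphi'(F)|$.
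- *$r\ge r_0$ and $\kappa=0$.* Here $f'(\zeta)\le\frac12(1+f'(0))<1+j$.
- *$r\ge r_0$, $\kappa>0$ and $\theta r\le C_1$.* Here $|\varphi'(F)|\ge C^{-1}e^{-r-r^2/4t}$, so again $J\le C\tau^{-4}|\varphi'(F)|$.
- *$\kappa>0$ and $\theta r\ge C_1$.* Here $\zeta\le e^{-r/2}$, so (H2) gives $f'(\zeta)<1+1/\tau$. ∎

## 3. Two tools

### Touching along a moving surface

Let $\Phi$ be smooth, with $\Phi(t,x')=0$ and $q=|\nabla\Phi(t,x')|>0$. At this point put
$$n=\nabla\Phi/q,\qquad \mathcal V=\big(-\Phi_t+\Delta\Phi-D^2\Phi(n,n)\big)/q.$$
The quantity $\mathcal V$ is normal velocity plus mean curvature. The implicit function theorem gives a smooth function $\chi$ with
$$\chi(t,0)=0,\qquad \Phi\big(\tilde t,\,x'+\eta-\chi(\tilde t,\eta)\,n\big)=0.$$
Differentiating gives $\nabla_\eta\chi=n$ and $\chi_t-\Delta_\eta\chi=-\mathcal V$ at $(t,0)$.

Suppose that $u$ is a solution, $r(\cdot)$ is smooth, and
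$$u(\tilde t,x+\eta)\ge w\big(\tilde t,\,r(\tilde t)+\chi(\tilde t,\eta)\big) \tag{7}$$
for small $\eta$ and for $\tilde t\le t$ near $t$, with equality at $(t,0)$. Comparing derivatives gives
$$\mathcal M_{\mathcal V-r'}[w]\ge0\quad\text{at }(t,r(t)). \tag{8}$$
Reversing (7) reverses (8).

### Gaussian sums

For nonempty $\Sigma\subset\mathbb Z^N$ put
$$Z_y=\frac{|x-y|^2}{4t}-t+\alpha\log t,\qquad p_y=\nabla Z_y=\frac{x-y}{2t},\qquad Z=Z_\Sigma=-\log\sum_{y\in\Sigma}e^{-Z_y}.$$
Let $\mathcal H[X]=X_t-\Delta X+|\nabla X|^2+1$, so that $(\partial_t-\Delta-1)e^{-X}=-e^{-X}\mathcal H[X]$.

If $X=-\log\sum_y e^{-X_y}$, write $\langle\cdot\rangle$ for the average with weights $e^{X-X_y}$. Then
$$\nabla X=\langle\nabla X_y\rangle,\qquad D^2X=\langle D^2X_y\rangle-\operatorname{Cov}(\nabla X_y),\qquad \mathcal H[X]=\langle\mathcal H[X_y]\rangle. \tag{9}$$
In particular,
$$\mathcal H[Z]=\frac{\kappa-1}{2t},\qquad D^2Z\le\frac I{2t}. \tag{10}$$

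Let $d=\operatorname{dist}(x,\Sigma)$ and $Y_y=(|x-y|^2-d^2)/8t\ge0$. Splitting the sum at $|x-y|=2(d+t)$ gives, for $t\ge2$,
$$\sum_{y\in\Sigma}e^{-Y_y}\le C(d+t)^N. \tag{11}$$
The weights for $Z$ are at most $e^{-2Y_y}$, so $\langle e^{Y_y}\rangle\le C(d+t)^N$. From (11) and Jensen's inequality,
$$Z=\frac{d^2}{4t}-t+O(\log(d+t)),\qquad |\nabla Z|^2\le\frac{d^2}{4t^2}+\frac{C\log(d+t)}t. \tag{12}$$
For large $t$, it follows that $Z\le0$ implies $d\le3t$, and that $Z\ge0$ implies $d\ge t$. We also note that $d^2/4t-t\ge d-2t$.

## 4. The lower bound

**Proposition 3.** *Given $b$ and $\lambda$, there are $t_*$ and $M$ with the following property. If every point of $\Sigma$ is within distance $b$ of $U_\rho$, $t\ge M$, and $Z_\Sigma(t,x)<-M$, then $u(t+t_*,x)>\lambda$.*

Passing to a subset, we may assume that $\Sigma$ is finite. Write $\tilde u(t,x)=u(t+t_*,x)>0$, with $t_*$ chosen below.

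For $S_0\le\tau\le t$, call $x'$ *$\tau$-invaded at time $t$* if
$$\tilde u(t,x)>w^-(t,\tau,r)\quad\text{whenever}\quad|x-x'|-h(\tau)\le r\le L(\tau). \tag{13}$$
By Lemma 2(i), this property is preserved when $\tau$ is decreased.

**Lemma 4.** *Let $\tau=\tau(t)\ge S_0$ on $[t_0,t_1]$. Let $\Phi$ be smooth on $[t_0,t_1]\times\mathbb R^N$, with $\{\Phi\le0\}$ compact, and put $\Omega_t=\{\Phi(t,\cdot)\le0\}$. Assume that every point of $\Omega_{t_0}$ is $\tau$-invaded at time $t_0$. Assume also that, at every zero of $\Phi$ which is not $\tau$-invaded,*
$$\nabla\Phi\ne0\quad\text{and}\quad\mathcal V+h'\le V_0-\varepsilon. \tag{14}$$
*Then every point of $\Omega_t$ is $\tau$-invaded at time $t$, for all $t\in[t_0,t_1]$.*

*Proof.* Otherwise, by compactness, there is a first time $t>t_0$ of failure. A non-invaded point of $\Omega_t$ has $\Phi<0$ or $\nabla\Phi\ne0$, so it is a limit of points of $\Omega_{\tilde t}$ as $\tilde t\uparrow t$. Hence (13) holds with $\ge$ for every $x'\in\Omega_t$.

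Choose $(x',x,r)$ giving equality. We may take $x'$ to be a nearest point of $\Omega_t$ to $x$. Since $w^-=\tilde u>0$, we have $-h<r<L$. Since $r$ may be increased, $w^-_r\le0$.

Suppose first that $\Phi(t,x')=0$. Then $x=x'+\varrho n$ with $0\le\varrho\le r+h$. The point $x'+\eta-\chi n$ belongs to $\Omega_{\tilde t}$, and its distance from $x+\eta$ is $|\varrho+\chi|\le r+h(t)+\chi$. So (7) holds for $\tilde u$ and $w^-$, with $r(\tilde t)=r+h(t)-h(\tilde t)$. Now (8) and (14) contradict Lemma 2(ii).

If $\Phi(t,x')<0$, then $x=x'$ and the same inequality holds with $\chi=\eta_1$. This corresponds to $\mathcal V=0$ and gives the same contradiction. ∎

*Proof of Proposition 3.*

**Step 1: a single point.** Take $T=\infty$, $y\in\Sigma$, and
$$\Phi=|x-y|^2-R(t)^2,\qquad R(t)=2t-(N+7)\log t.$$
Then
$$\mathcal V+h'=R'+\frac{N-1}R+\frac5t\le2-\frac3t\le V_0-\varepsilon.$$
At $t=S_0$, condition (13) on $\Omega_{S_0}$ holds as soon as $\tilde u$ exceeds a fixed number smaller than $1$ on a ball of fixed radius about $y$. By the definition of $\rho$, this is true for some $t_*$ depending only on $f$, $N$, $\rho$ and $b$.

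Lemma 4 and (12) now give a constant $K_1$ such that, for $t\ge S_0$,
$$Z(t,x)\le-K_1\log t\quad\Longrightarrow\quad x\text{ is $t$-invaded at time }t. \tag{15}$$

**Step 2: the induction.** Put $K=2K_1+N+6$ and fix any $T^*<\infty$. Consider the statement

> $\mathcal P(S)$: if $S\le t\le T^*$ and $Z(t,x)\le-K\log S$, then $x$ is $S$-invaded at time $t$.

It is vacuous for $S>T^*$. We show that $\mathcal P(S)$ holds whenever $\mathcal P(S')$ holds for all $S'\ge2S$, provided $S\ge S_1$. Here $S_1$ is independent of $T^*$ and $\Sigma$. Downward induction then gives $\mathcal P(S)$ for all $S\ge S_1$.

Let $S\le t_1\le T^*$ and $Z(t_1,x_0)\le-K\log S$. If $t_1\le S^2$, then (15) applies. Otherwise define $t_0\in[S,2S]$ by $1/t_0+1/t_1=1/S$, and take $T=t_0+t_1$. Then $\tau\ge S$ on $[t_0,t_1]$, with equality at both ends.

For a point $x_*$ to be chosen, set
$$\omega_y=x-y-\frac tT(x_*-y)=2\tau(p_y-p_*),\qquad p_*=\frac{x_*-x}{2s},\qquad\delta=\tau^{-4/3}.$$
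Define
$$\tilde Z=-\log\sum_{y\in\Sigma}e^{-Z_y-\delta|\omega_y|^2}\ \ge Z,\qquad \Phi=\tilde Z+2K_1\log S+h+\int_{t_0}^t3\varepsilon .$$

We choose $x_*$ by a pigeonhole argument. At $(t_1,x_0)$, the terms with $|p_y|>2$ contribute at most $\frac12$ to $e^{-Z}\ge1$. Cover $\overline B_2$ by $CS^N$ balls of radius $1/S$. The terms with $p_y$ in one of these balls carry a fraction at least $(2CS^N)^{-1}$ of $e^{-Z}$. Choose $x_*$ so that $p_*(t_1,x_0)$ is the centre of that ball.

These terms have $|\omega_y|\le2$, so $\tilde Z\le Z+N\log S+C$ at $(t_1,x_0)$. By the choice of $K$, we get $\Phi(t_1,x_0)\le0$. It remains to check the hypotheses of Lemma 4.

The hypothesis at $t_0$ follows from (15), because $t_0\le S^2$. A point with $Z\le-K\log2\tau$ is $\tau$-invaded: use $\mathcal P(2\tau)$ if $t\ge2\tau$, and (15) otherwise. So we need (14) only at zeros of $\Phi$ where
$$-K\log2\tau<Z\le\tilde Z\le0. \tag{16}$$

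**Step 3: concentration.** Fix a point satisfying (16), and take averages with the weights of $\tilde Z$. Then
$$\langle e^{\delta|\omega_y|^2}\rangle=e^{\tilde Z-Z}\le(2\tau)^K.$$
By (12) and (16), $d^2/4t-t=O(\log t)$. The weights are at most $e^{-Z_y}\le t^Ce^{-2Y_y}$, so (11) gives $\langle e^{Y_y}\rangle\le t^{C}$, after enlarging $C$.

For any $Y\ge0$ we have $\langle Y^2\rangle\le(1+\log\langle e^Y\rangle)^2$, because $(1+\log z)^2$ is concave on $z\ge1$. Also $|p_y|^2-1=2Y_y/t+O(t^{-1}\log t)$. Therefore
$$\langle|\omega_y|^4\rangle\le C\delta^{-2}\log^2\tau,\qquad\langle(|p_y|-1)^2\rangle\le Ct^{-2}\log^2t.$$

Put $\tilde p_y=p_y+2\delta\omega_y=p_*+(\frac1{2\tau}+2\delta)\omega_y$. Then $\nabla\Phi=\langle\tilde p_y\rangle$, and the two bounds give
$$\langle|\tilde p_y-\nabla\Phi|^4\rangle+\langle(|\tilde p_y|-1)^2\rangle\le C\tau^{-4/3}\log^2\tau.$$
In particular $q=|\nabla\Phi|=1+o(1)$. Every vector $p$ satisfies $0\le|p|-n\cdot p\le|p-qn|^2/2q$. Since $q=\langle n\cdot\tilde p_y\rangle$, we conclude that
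$$(q-1)^2+\operatorname{Var}(n\cdot\tilde p_y)=\langle(n\cdot\tilde p_y-1)^2\rangle\le C\tau^{-4/3}\log^2\tau. \tag{17}$$

**Step 4: the speed.** Direct calculation, together with $\delta'/\delta\ge-2/t$, gives
$$\mathcal H[Z_y+\delta|\omega_y|^2]=\frac{\kappa-1}{2t}+\Big(\delta'+\frac{2\delta}t+4\delta^2\Big)|\omega_y|^2-2N\delta\ \ge\ \frac{\kappa-1}{2t}-2N\delta .$$
By (9),
$$\begin{aligned}q\mathcal V&=q^2+1-\mathcal H[\tilde Z]-h'-3\varepsilon-\frac1{2t}-2\delta+\operatorname{Var}(n\cdot\tilde p_y)\\&\le2q-\frac\kappa{2t}-h'-3\varepsilon+2N\delta+\langle(n\cdot\tilde p_y-1)^2\rangle .\end{aligned}$$
Since $h'=O(1/\tau)$, (17) gives $\mathcal V+h'\le V_0-3\varepsilon+o(\varepsilon)$. Thus (14) holds when $S_1$ is large. Lemma 4 shows that $x_0$ is $S$-invaded at time $t_1$, which proves $\mathcal P(S)$.

**Step 5: conclusion.** Since $T^*$ was arbitrary, we may take $x=x'$ and $r=-\log S$ in (13) at any time $t\ge S$. This gives
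$$\tilde u(t,x)>\varphi(-\log S)-S^{-3}\quad\text{whenever}\quad Z(t,x)\le-K\log S.$$
Choose $S$ so large that the right side exceeds $\lambda$. ∎

## 5. The upper bound

**Proposition 5.** *Given $\lambda$, there is $S$ with the following property. If $U\subset\Sigma_0+\overline B_{\sqrt N}$ with $\emptyset\ne\Sigma_0\subset\mathbb Z^N$, $T>2S$, and $Z_{\Sigma_0}(T,0)\ge0$, then $u(T-2S,0)<\lambda$.*

We work with horizon $T$ on the interval $[S,T-S]$, where $\tau\ge S/2$.

### Enlarging the set

Put $m(y)=e^{-Z_y(T,0)}=T^{-\alpha}e^{T-|y|^2/4T}$, so that $\sum_{\Sigma_0}m\le1$. Let $\Sigma\supset\Sigma_0$ consist of all $y\in\mathbb Z^N$ such that
$$m(y)\le T^{1-N}\qquad\text{or}\qquad m(y)\le m(y_0)(1+|y-y_0|)^{-N-1}\ \text{ for some }y_0\in\Sigma_0.$$
The first condition reads $|y|\ge R$, for some $R=2T+O(\log T)$. Summing over unit shells shows that these points have bounded total mass. The second condition also contributes bounded mass, since $(1+|y|)^{-N-1}$ is summable. Moreover $m\le1$ on $\Sigma$. Hence
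$$\sum_\Sigma m\le C,\qquad|y|\ge2T-C\log T\quad\text{for }y\in\Sigma. \tag{18}$$

For $|y'|\ge|y|\ge T$ we have $m(y')/m(y)\le e^{-(|y'|-|y|)/2}$. The triangle inequality therefore gives, for lattice points $y'$,
$$y\in\Sigma,\quad|y'|\ge|y|+2(N+1)\log(1+|y-y'|)\quad\Longrightarrow\quad y'\in\Sigma. \tag{19}$$

From now on $Z=Z_\Sigma$. We have $d\le3T$ everywhere. If $|x|\ge\frac52T$, then $d\le\sqrt N$ and $Z<0$.

**Lemma 6.**

(a) *If $|x|\le s/4$, then $Z\ge\frac53s$.*

(b) *If $|x|>s/4$ and $Z\ge\ell$, then*
$$|\nabla Z|^2=\Big(1+\frac Zt\Big)\Big(1+O\Big(\frac{\log\tau}\tau\Big)\Big).$$

*Proof.* Write $x=|x|e$ with $|e|=1$.

**Case $t\le T/2$.** In (a), (18) gives $d-2t\ge\frac74s-C\log T$. Since $s\ge T/2$, the claim follows from (12).

In (b) we have $t\le d\le3T$ and $|x|>T/8$. Choose a lattice point $y'$ within $\sqrt N$ of $x+(d-3\sqrt N)e$. It satisfies $|y'-x|<d$, so $y'\notin\Sigma$. By (19), every $y\in\Sigma$ with $|y-x|\le3d$ satisfies
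$$|y|\ge|x|+d-C\log d.$$

Put $\varrho=d/24\le|x|$ and $x''=x-\varrho e$. The last inequality, and the triangle inequality for the remaining $y$, give $\operatorname{dist}(x'',\Sigma)=d+\varrho+O(\log d)$. By (12) and the semiconcavity in (10),
$$\frac{2d\varrho+\varrho^2}{4t}-C\frac dt\log d\ \le\ Z(t,x'')-Z(t,x)\ \le\ \varrho|\nabla Z|+\frac{\varrho^2}{4t}.$$
So $|\nabla Z|\ge(d-C\log d)/2t$. Together with (12), this shows that both $|\nabla Z|^2$ and $1+Z/t$ equal $\frac{d^2}{4t^2}\big(1+O(\frac{\log d}d)\big)$. Since $d\ge\tau$, (b) follows.

**Case $t\ge T/2$.** Now $s/2\le\tau\le s$. We use the identity
$$Z_y(t,x)=-\log m(y)+s-\frac{|x|^2}{4s}+\frac{|x-sy/T|^2}{4\tau}+\alpha\log\frac tT .$$
We claim that, for $z=2s-|x|\ge0$,
$$Z(t,x)=z+\frac{z^2}{4t}+O(\log s). \tag{20}$$
Note that $s-|x|^2/4s+z^2/4\tau=z+z^2/4t$, and that $s\log T/T\le\log s$.

For the lower bound in (20), use (18). It bounds the total mass and gives $|x-sy/T|\ge z-C\log s$.

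For the upper bound, keep only the lattice points within $\sqrt N$ of the cap
$$\{(R+\sqrt N)e':|e'|=1,\ |e'-e|\le1/s\}.$$
They belong to $\Sigma$, and there are at least $C^{-1}(T/s)^{N-1}$ of them. Each has $m(y)\ge C^{-1}T^{1-N}$ and $|x-sy/T|\le z+C\log s$. This proves (20), and (a) follows.

If $2s\le|x|\le\frac52T$, these same lattice points are at least as close to $x$ as to $2se$, so $Z\le C\log s<\ell$. Hence in (b) we have $s/4<|x|\le2s$. By (10) and (20),
$$|\nabla Z|\ge\frac{Z(t,0)-Z(t,x)-|x|^2/4t}{|x|}\ge1+\frac z{2t}-\frac{C\log s}s.$$
Squaring gives the lower bound in (b). The upper bound follows from (12). ∎

### The barrier

Set
$$\Phi=Z-\ell-\int_S^t3\varepsilon,\qquad\Omega_t=\{\Phi(t,\cdot)\ge0\},\qquad q=|\nabla Z|,\qquad q_0=1+\frac L{2t}.$$
The sets $\Omega_t$ lie in a fixed ball. We have $q_0^2=1+\ell/t$, $\ \ell'=q_0L'-(q_0-1)^2$, and
$$L'=L\Big(\frac1t-\frac1s\Big)\Big(\frac23+\frac1{\log\tau}\Big)=O(L/\tau).$$

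*On the boundary.* On $\{\Phi=0\}$ we have $Z=\ell+O(1)<\frac53s$. Lemma 6 therefore gives
$$q=q_0+O(\tau^{-1}\log\tau). \tag{21}$$
By (10),
$$q\mathcal V\ge q^2+1-\frac\kappa{2t}+\ell'+3\varepsilon=2q+(q-1)^2-(q_0-1)^2+q_0L'-\frac\kappa{2t}+3\varepsilon .$$
By (21), the right side equals $q(V_0+L')+3\varepsilon+O(L\tau^{-2}\log\tau)$, and the last term is $o(\varepsilon)$. Hence
$$\mathcal V-L'\ge V_0+\varepsilon\quad\text{on }\{\Phi=0\}. \tag{22}$$

*Inside.* On $\Omega_t$ define
$$v=w^+(t,L)\,e^{-(1-\beta)\Phi},\qquad\beta=s^{-2/3}\le\theta.$$
We show that $v$ is a strict supersolution there. Write $v=e^{-X}$ with $X=(1-\beta)\Phi+\ell-\log A$. By (10),
$$\mathcal H[X]=(1-\beta)\Big(\frac{\kappa-1}{2t}-3\varepsilon\Big)-\frac{A'}A+\beta B,\qquad B=1-(1-\beta)q^2+\ell'-\frac{2\Phi}{3s}.$$

If $|x|\le s/4$, Lemma 6(a) gives $B\le1-\frac{10}9+o(1)$. Otherwise Lemma 6(b) gives
$$B\le\ell'-\frac\ell t+O(\theta)=-L\Big(\frac1{3t}+\frac2{3s}\Big)+o(L/\tau).$$
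In both cases $B\le-L/4\tau$. Using Lemma 2(iii) and $\kappa\le3$, we get
$$\mathcal H[X]\le-\frac3t+\frac4s-\Big(\frac\tau s\Big)^{2/3}\frac{\log\tau}\tau+O(\tau^{-3})\le-\frac1{2\tau}.$$
For the last inequality, the first two terms suffice when $s\ge2t$. When $s\le2t$, we have $\tau/s\ge\frac13$ and the third term dominates.

Since $v\le e^{-L/2}$, we have $f(v)<(1+\frac1{2\tau})v$, by (H2) or because $f'(0)<1$. Therefore
$$v_t-\Delta v>f(v)\quad\text{on }\Omega_t. \tag{23}$$

### Proof of Proposition 5

Let $\tilde u$ be the solution started at time $S$ from the continuous datum $(1-\operatorname{dist}(\cdot,U))_+$. Then $\tilde u(t,\cdot)\ge u(t-S,\cdot)$. We claim that, for $t\in[S,T-S]$ and $x'\in\Omega_t$,
$$\tilde u(t,x')<v(t,x'), \tag{24}$$
$$\tilde u(t,x)<w^+(t,L-|x-x'|)\quad\text{for }|x-x'|\le L+h. \tag{25}$$

At $t=S$, points of $\Omega_S$ have $d\ge S$, so both left sides vanish. Suppose that there is a first time $t>S$ of failure. Since $\nabla\Phi\ne0$ on $\{\Phi=0\}$, every point of $\Omega_t$ is a limit of points of earlier sets $\Omega_{\tilde t}$. So (24) and (25) hold with $\le$ at time $t$. We exclude each kind of equality.

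*Equality in (24) with $\Phi>0$.* This contradicts (23).

*Equality in (24) with $\Phi=0$.* Compare one-sided derivatives at $x'$, using (24) in the direction $n$ and (25) in the direction $-n$. By Lemma 2(iii), this gives
$$(1-\beta)q\le-\frac{w^+_r}{w^+}(t,L)=q_0-2\theta+O(\tau^{-3}).$$
But (21) gives $(1-\beta)q\ge q_0-(1+o(1))\theta$, a contradiction.

*Equality in (25).* We now know that $\tilde u<v\le w^+(t,L)$ on $\Omega_t$, so $x\notin\Omega_t$. Since $w^+_r<0$, the point $x'$ is a nearest point of $\Omega_t$ to $x$. Thus $x=x'-\varrho n$ with $\varrho>0$. Also $\varrho<L+h$, because $w^+(t,-h)>1$.

The distance from $x+\eta$ to the point $x'+\eta-\chi n\in\Omega_{\tilde t}$ is $\varrho-\chi$. So the reverse of (7) holds with $r(\tilde t)=L(\tilde t)-\varrho$. This gives $\mathcal M_{\mathcal V-L'}[w^+]\le0$, contradicting (22) and Lemma 2(ii).

The claim is proved. By Lemma 6(a), $0\in\Omega_{T-S}$. Hence $u(T-2S,0)<v(T-S,0)\le e^{-L/2}$, which is less than $\lambda$ when $S$ is large. ∎

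## 6. Proofs of the main results

### Proof of the Theorem

Let $U$ be $b$-thick. The class of such sets is invariant under translation, so it suffices to prove (1) at $x=0$. Put
$$\Sigma=\{y\in\mathbb Z^N:\operatorname{dist}(y,U)\le\sqrt N\},\qquad k(y)=e^{-|y|}(1+|y|)^{-\alpha}.$$
The function $\log k$ is Lipschitz. Each point of $\Sigma$ lies within a bounded distance of a ball of radius $\rho$ contained in $U$, and $U\subset\Sigma+\overline B_{\sqrt N}$. Hence $e^{-D_U(0)}\asymp\sum_\Sigma k(y)$, uniformly over $b$-thick sets.

Writing $|y|=2t+z$, we have
$$e^{-Z_y(t,0)}=t^{-\alpha}e^{-z-z^2/4t},\qquad e^{2t}k(y)=(1+2t+z)^{-\alpha}e^{-z}.$$
These terms are comparable when $|z|\le\sqrt t$. The terms with $z>\sqrt t$ contribute $o(1)$ to either sum as $t\to\infty$. If some $y\in\Sigma$ has $z<-\sqrt t$, then both sums exceed $e^{\sqrt t/3}$.

So for every $M$ there is $C$ such that, for large $t$,
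$$D_U(0)<2t-C\ \Longrightarrow\ Z_\Sigma(t,0)<-M,\qquad D_U(0)\ge2t+C\ \Longrightarrow\ Z_\Sigma(t,0)\ge0.$$
Propositions 3 and 5 now give (1), after absorbing the fixed time shifts into $C$.

Next, put $d=\operatorname{dist}(x,U)$. Bound the integral defining $D_U$ from above by the integral over $\mathbb R^N\setminus B_d(x)$, and from below by the integral over one ball of radius $\rho$. This gives
$$d+(\alpha-N+1)\log(2+d)-C\le D_U(x)\le d+\alpha\log(2+d)+C. \tag{26}$$

For (2), it suffices to show that every $x$ with $D_U(x)<2t+C$ is within a bounded distance of $\{D_U<2t-C\}$. If $d\le t$, then $x$ itself is in this set, by (26).

Otherwise fix $H>0$. For large $t$ and each $y\in U$, one of the $2N$ points $x\pm He_i$ is closer to $y$ than $x$ is, by at least $H/(2\sqrt N)$. Therefore
$$\sum_{i,\pm}e^{-D_U(x\pm He_i)}\ge e^{H/(2\sqrt N)}e^{-D_U(x)}.$$
Taking $H$ large proves (2).

Finally, any $U$ lies between $U_\rho+B_\rho$ and $U+B_\rho$, and each of these sets is $\rho$-thick or empty. The last assertion follows by comparison, with the convention $D_\emptyset=+\infty$. ∎

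### Proof of Corollary A

The inclusions follow from (1) and (26).

For bounded thick $U$, the upper bound in (26) is attained up to $O(1)$. So the first coefficient is optimal.

For the second, let $U$ be the complement of widely separated balls $B_i(x_i)$, $i\in\mathbb N$. This set is thick, and the lower bound in (26) is attained up to $O(1)$ at each $x_i$. By (1), $x_i\in E_\lambda(t_i)$ at times $t_i\to\infty$ satisfying $i=2t_i+(N-1-\alpha)\log t_i+O(1)$. ∎

### Proof of Corollary B

By translation and comparison, we may take $x'=0$ and $\gamma(y')=\sigma\log(1+|y'|)$. This subgraph is thick.

Let $x=(0,X)$ with $X$ large. Points with $|x-y|>X+\log^2X$ contribute $O(e^{-X}X^{-p})$ to $e^{-D_U(x)}$, for every $p$. The other points of $U$ satisfy $|y_N|\le\log^2X$ and $|y'|^2\le CX\log^2X$. For them,
$$|x-y|=X-y_N+\frac{|y'|^2}{2X}+o(1).$$
Integrating in $y_N$ gives
$$e^{-D_U(x)}\asymp X^{-\alpha}e^{-X}\int_{\mathbb R^{N-1}}(1+|y'|)^\sigma e^{-|y'|^2/2X}\,dy'.$$
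In the three cases, the integral is of order $X^{(N-1+\sigma)/2}$, $\log X$ and $1$ respectively. Now apply (1).

For the last assertion, compare with the subgraphs of $(\sigma\pm\eta)\log(1+|y'|)\pm C_\eta$ and let $\eta\downarrow0$. The coefficient of $\log t$ is continuous in $\sigma$. ∎

### Proof of Corollary C

Pass to a subsequence along which $D_U(x_k)-2t_k\to z_1\in[-\infty,+\infty]$. The function $D_U$ is Lipschitz. So if $z_1$ is infinite, (1) shows that the limit is $0$ or $1$.

Otherwise $d_k=\operatorname{dist}(x_k,U)\to\infty$. By (26), the points with $|x_k-y|>d_k+\sqrt{d_k}$ contribute a vanishing fraction of $e^{-D_U(x_k)}$. Let $\pi_k$ be a nearest point of $\overline U$ to $x_k$. For the remaining $y\in U$, the opening condition gives
$$(d_k+\sqrt{d_k})^2\ge d_k^2+|y-\pi_k|^2-o(d_k)|y-\pi_k|,$$
so $|y-\pi_k|=o(d_k)$. Along a further subsequence, the directions $(x_k-y)/|x_k-y|$ therefore converge uniformly to a unit vector $e$. Hence
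$$D_U(x_k+x)-2t_k\to z_1+x\cdot e.$$

By (1), the limiting entire solution tends uniformly to $1$ as $x\cdot e-2t\to-\infty$, and to $0$ as $x\cdot e-2t\to+\infty$. Berestycki and Hamel [BH, Theorem 3.1] proved that, when $f$ is nonincreasing near $0$ and $1$, such a solution is a planar front in the variable $x\cdot e-2t$. By Lemma 1, its profile is a translate of $\varphi$. ∎

## References

[AHR] J. An, C. Henderson, L. Ryzhik, *Quantitative steepness, semi-FKPP reactions, and pushmi-pullyu fronts*, arXiv:2208.02880.

[BH] H. Berestycki, F. Hamel, *Generalized travelling waves for reaction-diffusion equations*, Contemp. Math. 446 (2007).

[BoH] E. Bouin, C. Henderson, *The Bramson delay in a Fisher-KPP equation with log-singular non-linearity*, arXiv:2009.00698.

[Br] M. Bramson, *Convergence of solutions of the Kolmogorov equation to travelling waves*, Mem. Amer. Math. Soc. 44 (1983).

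[Du] A. Ducrot, *On the large time behaviour of the multi-dimensional Fisher-KPP equation with compactly supported initial data*, Nonlinearity 28 (2015).

[ESS] L. C. Evans, H. M. Soner, P. E. Souganidis, *Phase transitions and generalized motion by mean curvature*, Comm. Pure Appl. Math. 45 (1992).

[FM] P. C. Fife, J. B. McLeod, *The approach of solutions of nonlinear diffusion equations to travelling front solutions*, Arch. Ration. Mech. Anal. 65 (1977).

[Ga] J. Gärtner, *Location of wave fronts for the multi-dimensional K-P-P equation and Brownian first exit densities*, Math. Nachr. 105 (1982).

[Gi] T. Giletti, *Monostable pulled fronts and logarithmic drifts*, arXiv:2105.12611.

[GHR] H. Guo, F. Hamel, L. Rossi, *Reaction-diffusion equations in periodic media: spreading speeds and spreading sets*, arXiv:2609.18795.

[HR1] F. Hamel, L. Rossi, *Spreading speeds and spreading sets of reaction-diffusion equations*, arXiv:2105.08344.

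[HR2] F. Hamel, L. Rossi, *Asymptotic one-dimensional symmetry for the Fisher-KPP equation*, arXiv:2207.05147.

[HR3] F. Hamel, L. Rossi, *Spreading, flattening and logarithmic lag for reaction-diffusion equations in $\mathbb R^N$: old and new results*, arXiv:2307.03555.

[Ki] R. Kiyono, *Convergence to pushed fronts and the behavior of level sets in monostable reaction-diffusion equations*, arXiv:2602.09806.

[Ma] B. Mallein, *Maximal displacement in the $d$-dimensional branching Brownian motion*, Electron. Commun. Probab. 20 (2015).

[MN] H. Matano, M. Nara, *Large time behavior of disturbed planar fronts in the Allen–Cahn equation*, J. Differential Equations 251 (2011).

[RR] J.-M. Roquejoffre, V. Roussier-Michon, *Nontrivial large-time behaviour in bistable reaction-diffusion equations*, Ann. Mat. Pura Appl. 188 (2009).

[RRR] J.-M. Roquejoffre, L. Rossi, V. Roussier-Michon, *Sharp large time behaviour in $N$-dimensional Fisher-KPP equations*, Discrete Contin. Dyn. Syst. 39 (2019).

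[Ro] F. Rothe, *Convergence to pushed fronts*, Rocky Mountain J. Math. 11 (1981).

[Uc] K. Uchiyama, *Asymptotic behavior of solutions of reaction-diffusion equations with varying drift coefficients*, Arch. Ration. Mech. Anal. 90 (1985).
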